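# Automatic sequences along Piatetski-Shapiro sequences: prime number theorem and entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c>1$ be a non-integer. We prove that for every automatic sequence $a$, the sequence $a(\lfloor n^c\rfloor)$ satisfies a prime number theorem and is orthogonal to the Möbius function. This removes the synchronization hypothesis from a theorem of Deshouillers, Drmota, Müllner, Shubin and Spiegelhofer. The underlying power-saving estimate holds uniformly for automata with up to $N^\delta$ states, where $N$ is the length of the sum. We also determine the entropy of $a(\lfloor n^c\rfloor)$ for every automatic sequence $a$.

## 1. Introduction

A sequence $a(n)$ is *$k$-automatic* if a finite automaton computes it from the base $k$ digits of $n$, read from the most significant one. It is *synchronizing* if some word sends all states to the same state. Write $N_H(a)$ for the number of subwords of length $H$. The *entropy* of a sequence is $\lim H^{-1}\log N_H$, and sequences of entropy zero are called *deterministic*. Sarnak conjectured that deterministic sequences are orthogonal to the Möbius function, and Müllner [14] proved this for automatic sequences.

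Less is known about the subsequences $a(\lfloor n^c\rfloor)$. Following Mauduit and Rivat [12], Deshouillers, Drmota and Morgenbesser [5] found their letter frequencies for $1<c<7/5$. For the Thue–Morse sequence, normality is known for $c<3/2$ [15], and the frequencies [20] and Möbius orthogonality [19] are known for $c<2$. Morgenbesser [13] treated the sum of digits in bases that are large in terms of $c$.

For synchronizing sequences and all non-integers $c>1$, Deshouillers, Drmota, Müllner, Shubin and Spiegelhofer [6] obtained the frequencies, a prime number theorem and Möbius orthogonality. Our first result extends all three to arbitrary automatic sequences. Put
$$\mathcal I(N)=\int_0^N a(\lfloor x^c\rfloor)\,dx .$$

**Theorem 1.1.** *Let $a$ be a complex-valued automatic sequence and $c>1$ a non-integer. There are $c_1,\delta>0$, depending on $a$ and $c$, such that*
$$\Big|\sum_{n\le N}\mu(n)a(\lfloor n^c\rfloor)\Big|+\Big|\sum_{n\le N}\Lambda(n)a(\lfloor n^c\rfloor)-\mathcal I(N)\Big|\ll N\exp\Big(-c_1\frac{(\log N)^{3/5}}{(\log\log N)^{1/5}}\Big).$$
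*If $a$ has a mean value $C$, then for each $w\in\{1,\mu,\Lambda\}$,*
$$\sum_{n\le N}w(n)a(\lfloor n^c\rfloor)=C\sum_{n\le N}w(n)+O(N^{1-\delta}).\tag{1.1}$$

Synchronizing sequences have a mean value, so (1.1) contains [6, Theorems 1.1 and 1.4]. Integer exponents must be excluded, as $a(n)=(-1)^n$ and $w=\Lambda$ show.

**Corollary 1.2.** *Let $a$ be automatic, $c>1$ a non-integer and $p_n$ the $n$th prime. Each letter has the same logarithmic frequency in $a(n)$, $a(\lfloor n^c\rfloor)$ and $a(\lfloor p_n^c\rfloor)$. If it has an ordinary frequency in one of these sequences, it has that frequency in all three.*

We deduce Theorem 1.1 from an estimate in which neither the exponent nor the constants depend on the automaton.

**Theorem 1.3.** *Let $c>1$ be a non-integer and $0<\theta<1$. There is $\delta=\delta(c,\theta)>0$ with the following property. Let $|a|\le1$ be generated by an automaton with at most $N^\delta$ states in a base $k\le N^\delta$. Then for $w\in\{1,\mu,\Lambda\}$ and $0\le u\le N^{c-\theta}$,*
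$$\sum_{n\le N}w(n)a(\lfloor n^c\rfloor)=\sum_{n\le N}w(n)a(\lfloor n^c+u\rfloor)+O_{c,\theta}(N^{1-\delta}).\tag{1.2}$$
*Moreover $\sum_{n\le N}a(\lfloor n^c\rfloor)=\mathcal I(N)+O_c(N^{1-\delta})$, and for every $B>0$,*
$$\Big|\sum_{n\le N}\mu(n)a(\lfloor n^c\rfloor)\Big|+\Big|\sum_{n\le N}\Lambda(n)a(\lfloor n^c\rfloor)-\mathcal I(N)\Big|\ll_{c,B}\frac N{(\log N)^B}.$$

A polynomial bound on the number of states is necessary, because a tree with $O(N\log N)$ states recognizes $\{\lfloor n^c\rfloor:n\le N\}$. We do not compute $\delta$; the proof gives a very small value.

It was also shown in [6] that $a(\lfloor n^c\rfloor)$ is deterministic when $a$ is synchronizing. The general case involves an invariant of Konieczny and Müllner [11]. A *cell* is the set of integers with a prescribed prefix and suffix in base $k$, a prescribed length modulo some integer, and a prescribed residue modulo an integer coprime to $k$. The *effective alphabet size* $r(a)$ is the largest $r$ for which there is a cell such that $a$ takes at least $r$ values on each of its subcells. It does not change when $k$ is replaced by a power. In [11] it is shown to govern the number of words that occur along all polynomials of a given degree taken together.

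**Theorem 1.4.** *For every automatic sequence $a$ and every non-integer $c>1$,*
$$r(a)^H\le N_H\big(a(\lfloor n^c\rfloor)\big)\le r(a)^H\exp(o(H)).$$
*In particular, $a(\lfloor n^c\rfloor)$ is deterministic if and only if $r(a)=1$.*

### 1.1. Plan of the paper

Section 2 proves Theorem 1.3. We write $n^c$ in a base $Q$ that is a small power of $N$, and study products of arbitrary functions of its digits. There are two main steps.

First we remove all digits but one by the Cauchy–Schwarz inequality. Removing digits in order to reach a Gowers norm is an idea of Spiegelhofer [20], who applied it along arithmetic progressions. We handle the nonlinear Taylor terms with the construction of Haight [8] and Ruzsa [18] of sets with many differences and few sums.

Then we pass from the Gowers norm to a Fourier coefficient by gradually lengthening the intervals on which $n^c$ is expanded. This uses Bergelson's PET induction [1], with a weight as in [7], and replacement by dual functions as in the work of Peluse and Prendiville [16].

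Section 3 deduces Theorem 1.1. Section 4 proves Theorem 1.4 from the first step and the structure theorem of [3].

### 1.2. Notation and standard results

We write $\mathrm e(x)=\exp(2\pi ix)$, $\mathbb T=\mathbb R/\mathbb Z$ and $[K]=\{1,\dots,K\}$. The distance to the nearest integer is $\|x\|$, averages are denoted by $\mathbb E$, and $\mathcal C$ is complex conjugation.

*Asymptotic conventions.* In Section 2 and Proposition 4.1, $N\to\infty$ along a sequence, and we pass to subsequences without comment. Objects may depend on $N$ unless they are called fixed. A quantity is *large* if its modulus is at least $N^{-o(1)}$, and *negligible* if it is $O(N^{-\rho})$ for a fixed $\rho>0$. A quantity that is not negligible is large along a subsequence.

*Standard results.* A *cylinder function* of $\mathbf x=(x_1,\dots,x_K)$ is a product of $1$-bounded functions, each independent of at least one variable. Let the $x_\nu$ be independent and let $\mathbf x'$ be an independent copy of $\mathbf x$. For $\omega\subseteq[K]$, let $\mathbf x_\omega$ have coordinates $x'_\nu$ for $\nu\in\omega$ and $x_\nu$ otherwise. For a cylinder function $g$, repeated use of Cauchy–Schwarz gives
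$$|\mathbb E_{\mathbf x}\,g(\mathbf x)F(\mathbf x)|^{2^K}\le\mathbb E_{\mathbf x,\mathbf x'}\prod_{\omega\subseteq[K]}\mathcal C^{|\omega|}F(\mathbf x_\omega).\tag{1.3}$$

If $j\ge3$ and $|f^{(j)}|\asymp\lambda$ on an interval $I$ of length $O(Y)$, then by [9, Theorem 1],
$$\sum_{n\in I}\mathrm e(f(n))\ll Y^{1+\varepsilon}\Big(\lambda^{\frac1{j(j-1)}}+Y^{-\frac1{j(j-1)}}+(Y^j\lambda)^{-\frac2{j^2(j-1)}}\Big).\tag{1.4}$$

If a polynomial of degree at most $D$ has largest coefficient of modulus $1$, then the subset of $[-1,1]^K$ where its modulus is at most $\varepsilon$ has measure $O_{D,K}(\varepsilon^{1/D})$ [2].

For $w\in\{\mu,\Lambda-1\}$ and $x^{3/4}\le y\le x$ we have $\sum_{x<n\le x+y}w(n)\ll_B y(\log x)^{-B}$ [17]. We also use the Erdős–Turán inequality, Vaughan's identities and the Vinogradov–Korobov bounds; see [10].

## 2. Proof of Theorem 1.3

### 2.1. Setup

Let $N^{1/2}/2\le Y\le N$. The *size* of a power sum $g(x)=\sum_\gamma\lambda_\gamma(x/Y)^\gamma$, written with distinct exponents, is $\langle g\rangle=\max|\lambda_\gamma|$.

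Fix $s\ge1$, $C_0\ge1$ and non-integers $\gamma_1,\dots,\gamma_s$, not necessarily distinct. All constants may depend on these. A *system* consists of numbers $1\le T_i\le Y^{C_0}$ and the following random objects on a finite probability space:

- a complex number $\zeta$ with $|\zeta|\le1$;
- an interval $I\subseteq[Y/2,2Y]$;
- functions $f_i(x)=\lambda_i(x/Y)^{\gamma_i}$ with $|\lambda_i|\asymp T_i$, for $1\le i\le s$.

With $\mathbf f=(f_1,\dots,f_s)$, we require that for fixed $0<\sigma\le1/5$, uniformly in $\xi\in\mathbb R^s$,
$$\mathbb P\big(\langle\xi\cdot\mathbf f\rangle<Y^{-\sigma}\max_i|\xi_i|T_i\big)\ll Y^{-\sigma}.\tag{2.1}$$
We write $\mathbb E_n$ for $\mathbb E\,Y^{-1}\sum_{n\in I}$, which has total mass at most $2$, and put
$$\mathcal S(G)=\mathbb E_n\,\zeta\,G(\mathbf f(n)).$$
The type I and type II sums in Vaughan's method will have this form.

Let $\kappa>0$ be small and fixed, let $Q=Y^{\kappa+o(1)}$ be an integer, and put $J=\lceil(C_0+1)/\kappa\rceil$. A *digit function* is a $1$-bounded function on a torus with Lipschitz constant at most $QY^{o(1)}$.

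### 2.2. Exponential sums

**Lemma 2.1.** *Fix a finite set $\Gamma$ of non-integers, integers $D\ge1$ and $K\ge0$, and $\sigma>0$. There is $\rho>0$ with the following property. Let $r_1,\dots,r_K$ be independent, with $r_\nu$ uniform on $R_\nu\ge Y^{1/5}$ consecutive integers in $[-R_\nu,R_\nu]$. Let*
$$\phi(x,\mathbf r)=\sum_{|\mathbf l|\le D}g_{\mathbf l}(x)\prod_\nu(r_\nu/R_\nu)^{l_\nu},$$
*where the $g_{\mathbf l}$ are real power sums with exponents in $\Gamma$ and size at most $Y^D$. Let $I\subseteq[Y/4,4Y]$ be an interval. If $\langle g_{\mathbf l}\rangle\ge Y^\sigma$ for some $\mathbf l$, then*
$$\mathbb E_{\mathbf r}\Big|\sum_{n\in I}\mathrm e(\phi(n,\mathbf r))\Big|\ll Y^{1-\rho}.$$
*If this $\mathbf l$ is nonzero, then also $\sum_{n\in I}|\mathbb E_{\mathbf r}\,\mathrm e(\phi(n,\mathbf r))|\ll Y^{1-\rho}$.*

*Proof.* First take a single power sum $g$ with $Y^{\sigma/2}\le\langle g\rangle\ll Y^D$. Then
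$$x^jg^{(j)}(x)=\sum_\gamma\lambda_\gamma(x/Y)^\gamma\,\gamma(\gamma-1)\cdots(\gamma-j+1).$$
For $|\Gamma|$ consecutive values $j\ge D+3$ the matrix of falling factorials is invertible, since it reduces to a Vandermonde matrix after nonzero factors are removed. So at each $x$, one of these $j$ satisfies $|g^{(j)}(x)|\gg\langle g\rangle Y^{-j}$. As $g^{(j+1)}\ll\langle g\rangle Y^{-j-1}$, we can split $I$ into $O(1)$ intervals, on each of which $|g^{(j)}|\asymp\langle g\rangle Y^{-j}$ for one $j$. Now (1.4) gives a power saving.

In general, some coefficient of the power sum $\phi(\cdot,\mathbf r)$ is a polynomial in the $r_\nu/R_\nu$ having a coefficient of modulus at least $Y^\sigma$. By the sublevel estimate in Section 1.2, $\langle\phi(\cdot,\mathbf r)\rangle\ge Y^{\sigma/2}$ except with probability $O((Y^{-\sigma/2}+Y^{-1/5})^{1/D})$. This proves the first bound. For the second, use Cauchy–Schwarz and apply the first to $\phi(x,\mathbf r)-\phi(x,\mathbf r')$. ∎

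### 2.3. A sparse covering

The next lemma is a variant of the construction in [8, 18].

**Lemma 2.2.** *For $d\ge1$ and $\varepsilon>0$ there are $q$ and a $q$-periodic map $\pi:\mathbb Z\to\{0,\dots,q-1\}$ with $\pi(0)=0$ such that the $q$-periodic set*
$$V=\{x_1-\pi(x_1)-\dots-\pi(x_t):1\le t\le d,\ x_i\in\mathbb Z\}$$
*has density at most $\varepsilon$.*

*Proof.* Put $q_0=1$. For $0\le\nu<d$, each residue $r\bmod q_\nu$ and each $1\le j\le d$, choose a new prime $p_{\nu,r,j}>d$, and put $q_{\nu+1}=q_\nu\prod_{r,j}p_{\nu,r,j}$. Take the primes so large that the sum of all their reciprocals is at most $\varepsilon$. Let $q=q_d$. Define $\pi(x)$ modulo $p_{\nu,r,j}$ to be $x/j$ if $x\equiv r\pmod{q_\nu}$, and $0$ otherwise.

Given $x_1,\dots,x_t$, let $j_\nu$ count the $i$ with $x_i\equiv x_1\pmod{q_\nu}$. Since $d\ge j_0\ge\dots\ge j_d\ge1$, we have $j_\nu=j_{\nu+1}=j$ for some $\nu$. Modulo $p_{\nu,x_1,j}$, exactly $j$ of the terms $\pi(x_i)$ are given by $x_1/j$, and the others vanish. Thus every element of $V$ is divisible by one of the chosen primes. ∎

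**Lemma 2.3.** *Let $d\ge1$ and $0<\eta\le1/d$. There is $\sigma>0$ such that for every $\varepsilon>0$ there is $K_0\ge1/\varepsilon$ with the following property. For all sufficiently large $J$ and all $j_0\in[J]$ there are sets of integers $A\subseteq[0,\eta J]$ and $E\subseteq[-J,J]$, with $|A|=K_0$, such that:*

1. *$|E|\le\varepsilon J$, and the $\sigma J$-neighbourhood of $E$ has measure at most $\eta J$;*
2. *$j_0-\alpha_1-\dots-\alpha_t\in E$ for $1\le t\le d$ and $\alpha_i\in A$;*
3. *for each $j\in[J]\setminus\{j_0\}$ there is $\alpha(j)\in A$ such that $j_0-j+\alpha(j)\notin A$, and $j-\alpha(j)-\alpha_2-\dots-\alpha_t\in E$ for $1\le t\le d$ and $\alpha_i\in A$.*

*Proof.* For $\nu=1,2$ take $q_\nu,\pi_\nu,V_\nu$ from Lemma 2.2 with parameters $d+1$ and $\varepsilon_\nu$. Put $\Delta_2=\lfloor\eta J/(q_1q_2)\rfloor$ and $\Delta_1=q_2\Delta_2$. We may assume $\Delta_2>2q_1q_2$. Let $A$ be the union of the pairs
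$$\{\Delta_2u,\ \Delta_2u+u+1\},\qquad u\in q_2\pi_1(\mathbb Z)+\pi_2(\mathbb Z).$$
Each difference $u+1$ occurs only once in $A$, so no nonzero translate of a pair lies in $A$. For $j\ne j_0$ we can therefore choose $\alpha(j)$ with $j_0-j+\alpha(j)\notin A$ from the pair with
$$u=q_2\pi_1(\lfloor j/\Delta_1\rfloor)+\pi_2(\lfloor j/\Delta_2\rfloor).$$

Let $E$ consist of the numbers required by (2) and (3). For each $\nu$, every element of $E$ lies within $O_d(\Delta_\nu)$ of $\Delta_\nu V_\nu\cup(j_0+\Delta_\nu V_\nu)$. Since $q_\nu\Delta_\nu\le J$, the $\Delta_\nu$-neighbourhood of $E$ has measure $O_d(\varepsilon_\nu J)$. Take $\varepsilon_1$ to be a small multiple of $\eta$, put $\sigma=\eta/(2q_1)$, and take $\varepsilon_2$ to be a small multiple of $\varepsilon$. This gives (1). Finally, $|A|$ is independent of $J$, and $A+E\supseteq[J]$ gives $|A|\ge1/\varepsilon$. ∎

### 2.4. Isolating one digit

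**Proposition 2.4.** *Fix $0<\theta\le1$ and $\mathbf e_1,\dots,\mathbf e_r\in\mathbb Z^s$, and put $\mathbf e_\nu=\mathbf e_1$ for $\nu>r$. There is $K_0\ge\max(r,2)$ such that the following holds for every sufficiently small $\kappa$.*

*Let $G(\mathbf v)=\prod_{j\le J}F_j(\mathbf v/Q^j)$, with digit functions $F_j$ on $\mathbb T^s$, and suppose that $\mathcal S(G)$ is large. Let $j_0\in[J]$ satisfy $Q^{j_0}\le T_iY^{-\theta}$ whenever some $\mathbf e_\nu$ has nonzero $i$th coordinate. Then there are an integer $X=QY^{-o(1)}\le Q$, a point $\mathbf v$ and a cylinder function $g$ for which*
$$\mathbb E_{0\le x_1,\dots,x_{K_0}<X}\ g(\mathbf x)\,F_{j_0}\Big(\mathbf v+\sum_\nu x_\nu\mathbf e_\nu/Q\Big)$$
*is large.*

*Proof.* We shift $n$ by multiples of an integer $m$, chosen so that a sparse set of digits of the Taylor coefficients has prescribed values.

**Step 1: Parameters.** Put $d=\lceil6(C_0+1)/\theta\rceil$ and $\eta=\theta/(13sd(C_0+2))$. Take $\sigma,K_0,A,E$ from Lemma 2.3, where $\varepsilon$ will be chosen small in terms of $\sigma,\theta,r$. Index the vectors $\mathbf e_\nu$ by $A$.

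Choose a large $\delta\to0$ such that $|\mathcal S(G)|\ge\delta$ and all Lipschitz constants are at most $Q/\delta$. Put $X=\lfloor\delta^3Q\rfloor$. Since $Q^J\le Y^{C_0+2}$, for $0\le x_\alpha<X$ we have
$$z(\mathbf x):=\sum_{\alpha\in A}Q^\alpha x_\alpha\le Y^{\theta/6}.$$

For $M\in[Y^{1-\theta/2},Y^{1-\theta/3}]$ and $1\le t\le d$, put $T_{i,t}=T_i(M/Y)^t$. The range of $\log_QM$ has length greater than $2sd\eta J$. By Lemma 2.3(1), we can choose $M$ so that every $\log_QT_{i,t}$ is at distance at least $\sigma J$ from $E$. After rounding $M$ to an integer, for all $b\in E$ and all $i,t$ we have
$$Q^b\le T_{i,t}Y^{-\sigma}\qquad\text{or}\qquad Q^b\ge T_{i,t}Y^\sigma.\tag{2.2}$$
Let $E_{i,t}$ be the set of $b\in E$ satisfying the first inequality. For $1\le m\le M$ define
$$\mathbf y_t(n,m)=\mathbf f^{(t)}(n)\frac{m^t}{t!},\qquad\mathbf y_1^*=\sum_{\alpha\in A}\mathbf e_\alpha Q^{j_0-1-\alpha},\qquad\mathbf y_t^*=0\quad(t\ge2).$$
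Their coordinates $y_{i,t}$ and $y^*_{i,t}$ are $O(T_{i,t})$.

**Step 2: A weight.** Let $\psi:\mathbb T\to[0,1]$ be a standard smooth bump, equal to $1$ for $\|v\|\le Q^{-d-2}$ and to $0$ for $\|v\|\ge2Q^{-d-2}$. Consider
$$\prod_{i,t}\ \prod_{b\in E_{i,t}}\psi\big((y_{i,t}-y_{i,t}^*)/Q^b\big)$$
as a periodic function of free real variables $y_{i,t}$. It equals $1$ when at most $sd(d+2)|E|$ specified base $Q$ digits of the numbers $y_{i,t}-y^*_{i,t}$ vanish. Its mean is therefore at least $Y^{-O(\varepsilon)}$, with a constant independent of $\varepsilon$ and $\kappa$. Divide by this mean, substitute $y_{i,t}(n,m)$, and call the result $W(n,m)$.

The Fourier coefficients of $\psi$ have absolute sum $O(1)$. Those beyond $Q^{d+3}$ contribute less than any fixed power of $Y^{-1}$. Hence
$$W=1+\sum_{\xi\ne0}c_\xi\,\mathrm e\Big(\sum_{i,t}\xi_{i,t}y_{i,t}\Big)+O(Y^{-1}),\qquad\sum_\xi|c_\xi|\ll Y^{O(\varepsilon)}.$$
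Here $\xi_{i,t}\ll Y^{C_0+3}$ is an integer multiple of $Q^{-\max E_{i,t}}$, and is zero if $E_{i,t}$ is empty. By (2.2), $\xi_{i,t}\ne0$ implies $|\xi_{i,t}|T_{i,t}\ge Y^\sigma$.

Take an integer $0\le z\le Y^{\theta/6}$ and a frequency $\xi\ne0$, and put $g_t=\sum_i\xi_{i,t}f_i$. At $(n-mz,m)$ the phase is $\sum_tg_t^{(t)}(n-mz)m^t/t!$. Expand it in powers of $m$, with error $O(Y^{-1})$, to an order depending only on $C_0$ and $\theta$.

Let $t$ be the least index with some $\xi_{i,t}\ne0$. The coefficient of $(m/M)^t$ is then $M^tg_t^{(t)}(n)/t!$. By (2.1), its size is $\gg Y^{\sigma/2}$ except with probability $O(Y^{-\sigma/2})$. Lemma 2.1 gives
$$\mathbb E_n\big|\mathbb E_mW(n-mz,m)-1\big|\ll Y^{O(\varepsilon)-\rho},\tag{2.3}$$
where $\rho>0$ is independent of $\varepsilon$ and $\kappa$. Choose $\varepsilon$ so that both (2.3) and $Y^{-\theta/6}\sup W$ are negligible.

Translating $I$ by $mz$ changes $O(Y^{1-\theta/6})$ terms. Thus, up to a negligible error,
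$$\mathcal S(G)=\mathbb E_n\,\zeta\,\mathbb E_m\,W(n,m)\,\mathbb E_{\mathbf x}\,G\big(\mathbf f(n+mz(\mathbf x))\big).$$
By (2.3) with $z=0$, the total weight is at most $2+o(1)$. So there are a sample of the system and $n,m$ such that
$$W(n,m)\ne0,\qquad\big|\mathbb E_{\mathbf x}\,G(\mathbf f(n+mz(\mathbf x)))\big|\ge\delta/3.\tag{2.4}$$

**Step 3: Removing the other digits.** For these $n,m$ we have
$$\|(y_{i,t}-y^*_{i,t})/Q^b\|\ll Q^{-d-2}\qquad\text{for all }b\in E.\tag{2.5}$$
For $b\in E_{i,t}$ this follows from $W\ne0$. Otherwise it follows from (2.2), if $\kappa$ is small. Taylor's formula gives
$$\frac{\mathbf f(n+mz(\mathbf x))}{Q^j}=\frac{\mathbf f(n)}{Q^j}+\sum_{\alpha,\alpha'\in A}\mathbf e_{\alpha'}Q^{j_0-j+\alpha-\alpha'-1}x_\alpha+\sum_{t=1}^d\sum_{\alpha_1,\dots,\alpha_t\in A}\frac{\mathbf y_t-\mathbf y_t^*}{Q^{j-\alpha_1-\dots-\alpha_t}}\,x_{\alpha_1}\cdots x_{\alpha_t}+O(Y^{-1}).$$
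A term of the first sum is $O(X/Q^2)$ modulo $1$ unless $\alpha'=j_0-j+\alpha$.

If $j\ne j_0$, Lemma 2.3(3) and (2.5) show that every term containing $x_{\alpha(j)}$ is $O(X/Q^2)$ modulo $1$. So the factor $F_j$ is independent of $x_{\alpha(j)}$, up to an error $O(\delta^2)$.

If $j=j_0$, Lemma 2.3(2) shows that the expression is $\mathbf f(n)/Q^{j_0}+\sum_\alpha x_\alpha\mathbf e_\alpha/Q+O(X/Q^2)$ modulo $1$. The proposition now follows from (2.4). ∎

### 2.5. Cube norms

A *complex* on $[K]$ is a nonempty family $\mathcal D$ of proper subsets of $[K]$ that is closed under taking subsets. For $\mathbf z=(z_S)_{S\in\mathcal D}$, put $z(\omega)=\sum_{S\in\mathcal D,\,S\subseteq\omega}z_S$. For $F:\mathbb T\to\mathbb C$ define
$$\|F\|_{\mathcal D}^{2^K}=\int_{\mathbb T^{\mathcal D}}\prod_{\omega\subseteq[K]}\mathcal C^{|\omega|}F(z(\omega))\,d\mathbf z=\int_{\mathbb T}F\cdot F^{\mathcal D}.$$
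Here the *dual function* $F^{\mathcal D}(z_\emptyset)$ is the integral of the factors with $\omega\ne\emptyset$ over the variables $z_S$ with $S\ne\emptyset$. The dual of a digit function is a digit function.

The sets of size at most one give the Gowers norm $U^K$. The complex of all proper subsets gives $\sum_\xi|\widehat F(\xi)|^{2^K}$. For $K\ge2$ and $|F|\le1$, this is large exactly when some Fourier coefficient is large.

Fix $\nu\in[K]$ and condition on the $z_S$ with $S\cup\{\nu\}\notin\mathcal D$. The restrictions of $z(\cdot)$ to the two faces in direction $\nu$ are then independent and identically distributed. Cauchy–Schwarz in each direction gives, for $1$-bounded $F_\omega$,
$$\Big|\int\prod_\omega\mathcal C^{|\omega|}F_\omega(z(\omega))\,d\mathbf z\Big|\le\|F_\emptyset\|_{\mathcal D}.\tag{2.6}$$
The quantity $\|F\|_{\mathcal D}$ is invariant under translation and conjugation. Since $[K]\notin\mathcal D$, it is also invariant under multiplication by characters.

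**Lemma 2.5.** *Given $K_0$ and $d$, there is $K>d$ such that $\|F\|_{U^{K_0}}^{2^{K_0}}\le\|F\|_{\mathcal D}$ for every continuous $1$-bounded $F$ and every complex $\mathcal D$ on $[K]$ whose sets have size at most $d$.*

*Proof.* Let $q$ be prime, and identify $\mathbb F_q$ with $q^{-1}\mathbb Z/\mathbb Z$. Let $P_1,\dots,P_r:\mathbb F_q^K\to\mathbb F_q^{K_0}$ be polynomial maps of degree at most $d$. We claim that if $K$ is sufficiently large in terms of $r$ and $d$, then for $1$-bounded $g$ and $F_i$,
$$\Big|\mathbb E_{\mathbf x,\mathbf h}\,g(\mathbf x)\prod_iF_i(\mathbf h+P_i(\mathbf x))\Big|^{2^K}\le\mathbb E_{\mathbf x,\mathbf x'}\prod_\omega\mathcal C^{|\omega|}g(\mathbf x_\omega).$$

At step $\nu$, apply Cauchy–Schwarz to duplicate $x_\nu$, and fix $x'_\nu-x_\nu$. This differences $g$, removes the constant $P_i$, and replaces every other $P_i$ by two translates with the same leading form. If any polynomials remain, subtract one of least degree from all of them by translating $\mathbf h$. The vector counting the distinct leading forms of degrees $d,d-1,\dots,1$ decreases lexicographically, while the number of polynomials at most doubles. By induction on this vector, the family is empty after $O_{r,d}(1)$ steps. The remaining steps only difference $g$. This proves the claim.

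Now let $P(\mathbf x)=\sum_{S\in\mathcal D}z_S\prod_{\nu\in S}x_\nu$. Apply the claim to $g=F\circ P$ and the factors $\mathcal C^{|\omega|}F(P(\mathbf x)+\sum_{\nu\in\omega}h_\nu)$ with $\emptyset\ne\omega\subseteq[K_0]$. Average over $z_S\in\mathbb F_q$ and use Hölder's inequality.

The average inside the left side becomes $\|F\|_{U^{K_0}(\mathbb F_q)}^{2^{K_0}}$. If $x_\nu\ne x'_\nu$ for all $\nu$, then $(P(\mathbf x_\omega))_\omega$ is distributed like $(z(\omega))_\omega$. So the right side tends to $\|F\|_{\mathcal D}^{2^K}$ as $q\to\infty$. ∎

**Lemma 2.6.** *Let $F$ be a digit function on $\mathbb T$, and let integer variables range over $[0,X)$, where $X=QY^{-o(1)}\le Q$.*

1. *If $\mathbb E_{\mathbf x}\,g(\mathbf x)F(v+\sum_{\nu\le K_0}x_\nu/Q)$ is large for a cylinder function $g$, where $K_0\ge2$, then $\|F\|_{U^{K_0}}$ is large.*
2. *If $\mathbb E_{(x_S)_{S\in\mathcal D}}\prod_\omega\mathcal C^{|\omega|}F(v_\omega+x(\omega)/Q)$ is large for some $v_\omega$, then $\|F\|_{\mathcal D}$ is large.*

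*Proof.* For a suitable $\delta=Y^{-o(1)}$, the Lipschitz bound lets us replace each $x/Q$ by a uniform variable on
$$B=\{(x+u)/Q:0\le x<X,\ 0\le u<\delta\}\subseteq\mathbb T.$$
This set has large measure. For (1), absorb the factors $1_B$ into $g$ and use (1.3).

For (2), note that $1_B(z)=1_{[0,X/Q)}(z)\,1_{[0,\delta)}(Qz)$. By Fejér means, this is approximated in $L^1$, to any prescribed accuracy $Y^{-o(1)}$, by a $1$-bounded trigonometric polynomial with $Y^{o(1)}$ terms. So the integral over $\mathbb T^{\mathcal D}$, twisted by some character of $\mathbf z$, is large. By Möbius inversion, this character is a product of characters of the $z(\omega)$. Apply (2.6). ∎

A linear functional $\mathcal L$ is *controlled by* $\mathcal D$ if $\|F\|_{\mathcal D}$ is large whenever $F$ is a digit function with $\mathcal L(F)$ large.

**Lemma 2.7.** *Let $\mathcal L(F)=\int F\,d\mathfrak m$, where the complex measure $\mathfrak m$ satisfies $|\mathfrak m|(B)\le Y^{o(1)}|B|$ for arcs $B$ of length at least $Q^{-2}$. Suppose that $\mathcal L$ is controlled by $\mathcal D$ and is large on some digit function. Then $\mathcal L(G^{\mathcal D})$ is large for some digit function $G$.*

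*If $\mathcal D$ consists of all proper subsets of $[K]$, with $K\ge2$, then $\mathcal L$ is large on a character of frequency at most $QY^{o(1)}$.*

*Proof.* Let $\mathcal L(F)$ be large. Take the uniform density $\varphi$ on a symmetric arc of length $Q^{-1}Y^{-o(1)}$, short enough that $\mathcal L(F*\varphi)=\int F\cdot(\mathfrak m*\varphi)$ is large. Put $G_0=\mathfrak m*\varphi*\varphi$. Then $\mathcal L(\overline{G_0})=\int|\mathfrak m*\varphi|^2$ is large.

A multiple $G=Y^{-o(1)}G_0$ is a digit function, so $\|G\|_{\mathcal D}$ is large. Hence $\int G_0G^{\mathcal D}=\mathcal L(G^{\mathcal D}*\varphi*\varphi)$ is large, and a translate of $G$ has the required property.

In the last case, some $\widehat{G_0}(\xi)=\widehat{\mathfrak m}(\xi)\widehat\varphi(\xi)^2$ is large. This forces $|\xi|\le QY^{o(1)}$ and makes $\widehat{\mathfrak m}(\xi)$ large. ∎

### 2.6. An inverse theorem

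**Proposition 2.8.** *Fix $0<\theta\le1$, and let $\kappa$ be sufficiently small. Let $G(\mathbf v)=\prod_{i\le s}\prod_{j\le J}F_{i,j}(v_i/Q^j)$, with digit functions $F_{i,j}$ on $\mathbb T$. If $\mathcal S(G)$ is large, then $F_{i,j}$ has a large Fourier coefficient whenever $Q^j\le T_iY^{-\theta}$.*

*Proof.* Call $D=\log_Y(T_i/Q^j)$ the *depth* of the position $(i,j)$. A position is *controlled by* $\mathcal D$ if, for all choices of digit functions, $\|F_{i,j}\|_{\mathcal D}$ is large whenever $\mathcal S(G)$ is.

By Proposition 2.4, applied to unit vectors, and Lemma 2.6(1), positions of depth at least $1/2$ are controlled by $U^{K_0}$, where $K_0$ is independent of $\kappa$. Take $K$ from Lemma 2.5 with $d=\lfloor2C_0\rfloor$.

For $S\subseteq[K]$ put $\beta(S)=\sum_{\nu\in S}(1+2^{-\nu})$. These numbers are $2^{-K}$-separated and less than $K+1$. List the proper subsets as $S_0=\emptyset,S_1,\dots,S_P$ in order of increasing $\beta$, and put
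$$\beta_p=\beta(S_p),\qquad\mathcal D_p=\{S_0,\dots,S_p\}.$$
Each $\mathcal D_p$ is a complex. Put $t_0=\theta/(2K+2)$ and $\sigma_0=t_02^{-K-1}$. We choose $\tau>0$ small in terms of these constants, and then $\kappa$ small in terms of $\tau$. For $t_0\le t\le1/2$ consider the assertion

**A$(t)$:** for $1\le p\le P$, every position of depth at least $t\beta_p+\tau$ is controlled by $\mathcal D_p$.

Depths are at most $C_0$. So A$(1/2)$ only concerns complexes whose sets have size at most $2C_0$, and it follows from Lemma 2.5. The proposition follows from A$(t_0)$.

It suffices to assume A$(t)$ and to show that a position $(i_0,j_0)$ of depth in
$$[t\beta_{p_0}+\tau/2,\ t\beta_{p_0}+\tau)\qquad(1\le p_0\le P)$$
is controlled by $\mathcal D_{p_0}$. This lets us decrease $t$ by up to $\tau/(2K+2)$, and a bounded number of such steps reaches $t_0$. Suppose, then, that $\mathcal S(G)$ is large.

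**Step 1: Replacing functions.** Divide the positions into four classes according to their depth $D$:

- *top*: $D\le t\beta_1-\tau$;
- *window $p$*: $|D-t\beta_p|<\tau$, where $1\le p\le P$;
- *gap $p$*: $t\beta_p+\tau\le D\le t\beta_{p+1}-\tau$, where $1\le p<P$;
- *bottom*: $D\ge t\beta_P+\tau$.

At a position of depth at least $t_0$, Lemma 2.1 and the Erdős–Turán inequality give the hypothesis on $\mathfrak m$ in Lemma 2.7. By A$(t)$, we may successively replace each function in gap $p$ by a $\mathcal D_p$-dual function, and each bottom function by a character. The sum stays large, and $F_{i_0,j_0}$ is unchanged.

We also replace the window functions by their Fejér means of degree $Q^2$. These are digit functions, and the uniform error is negligible. Let $U_{i,p}(v)$ be the product of the $F_{i,j}(v/Q^j)$ over the $j$ with $(i,j)$ in window $p$.

**Step 2: Cubes.** Let $x_\nu,x'_\nu$ be independent and uniform on $[R_\nu]$, where $R_\nu=\lfloor Y^{1-t\beta(\{\nu\})}\rfloor$. Put
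$$n_\omega=n+\sum_{\nu\notin\omega}x_\nu+\sum_{\nu\in\omega}x'_\nu.$$
Define $z_{i,S}$ by $f_i(n_\omega)=\sum_{S\subseteq\omega}z_{i,S}$. These are finite differences, so
$$z_{i,S}\ll T_iY^{-t\beta(S)}.\tag{2.7}$$

Consider a phase $\phi=\sum_{i,S}\xi_{i,S}z_{i,S}$ with $|\xi_{i,S}|\le Y$. Expand it about $n_\emptyset$ in the variables $r_\nu=x'_\nu-x_\nu$, with error $O(Y^{-1})$. The coefficient of $\prod_{\nu\in S}r_\nu$ is exactly $\sum_i\xi_{i,S}f_i^{(|S|)}(n_\emptyset)$. Hence (2.1) and Lemma 2.1 give the following fact.

$(*)$ If $|\xi_{i,S}|T_iY^{-t\beta(S)}\ge Y^\sigma$ for some $i,S$, then $\mathbb E_n\mathbb E_{\mathbf x,\mathbf x'}\mathrm e(\phi)\ll Y^{-\rho(\sigma)}$. If $S\ne\emptyset$, the same bound holds for $\mathbb E_n\mathbb E_{\mathbf x}|\mathbb E_{\mathbf x'}\mathrm e(\phi)|$. The function $\rho(\sigma)>0$ is independent of $t,\tau,\kappa$.

**Step 3: Removing the top and the gaps.** Replace $n$ by $n_\emptyset$ in $\mathcal S(G)$ and average over $\mathbf x$. The error is negligible. The top functions are independent of $\mathbf x$ up to $O(Q^2Y^{-\tau})$.

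Let $F^{\mathcal D_p}$ be the function at a position $(i,j)$ in gap $p$. We claim that
$$F^{\mathcal D_p}\big(f_i(n_\emptyset)/Q^j\big)-\mathbb E_{\mathbf x'}\prod_{\omega\ne\emptyset}\mathcal C^{|\omega|}F\big(f_i(n_\omega)/Q^j\big)$$
has negligible mean absolute value. By (2.7), the variables $z_{i,S}/Q^j$ with $S\notin\mathcal D_p$ are $O(Y^{-\tau})$ and may be dropped. Replace $F$ by its Fejér mean of degree $Q^2$, and expand the product in the variables with $S\in\mathcal D_p\setminus\{\emptyset\}$. The constant term is the dual function. Each of the other $Q^{O_K(1)}$ terms satisfies $(*)$ with $\sigma=\tau$. This proves the claim for small $\kappa$.

For fixed $n$ and $\mathbf x'$, the product over $\omega\ne\emptyset$ is a cylinder function of $\mathbf x$. Use an independent copy of $\mathbf x'$ for each gap position, and apply (1.3) and Hölder's inequality. We find that
$$\mathbb E_n\mathbb E_{\mathbf x,\mathbf x'}\ \mathrm e\Big(\sum_i\xi_iz_{i,[K]}\Big)\prod_{i,p}\prod_\omega\mathcal C^{|\omega|}U_{i,p}(f_i(n_\omega))\tag{2.8}$$
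is large. The frequencies $\xi_i$ come from the bottom characters.

**Step 4: Separating the windows.** Put
$$\Theta_{i,p}\big((z_S)_{S\in\mathcal D_p}\big)=\prod_\omega\mathcal C^{|\omega|}U_{i,p}(z(\omega)).$$
This is a $1$-bounded periodic trigonometric polynomial with $Y^{O_K(\tau)}$ terms. A nonzero frequency $\xi$ in any of its variables satisfies
$$Y^{t\beta_p-\tau}\le|\xi|T_i\le Y^{t\beta_p+2\tau}.\tag{2.9}$$
By (2.7), dropping the $z_{i,S}$ with $S\notin\mathcal D_p$ from the $(i,p)$ factor of (2.8) costs $O(Y^{2\tau-2\sigma_0})$. That factor then becomes $\Theta_{i,p}$.

Let $\Phi_{i,p}(z_{S_p})$ be the mean of $\Theta_{i,p}$ over all its other variables. We claim that replacing every $\Theta_{i,p}$ by $\Phi_{i,p}$ changes (2.8) negligibly.

In a discarded Fourier term, some $\Theta_{i,p}$ has a nonzero frequency in a variable $z_{i,S_{p'}}$ with $p'<p$. For these $i$ and $p'$, take the largest such $p$. By (2.9), its frequency dominates those from the other windows. So the total frequency of $z_{i,S_{p'}}$ is $\gg Y^{t\beta_p-\tau}/T_i$, and $(*)$ applies with $\sigma=\sigma_0$. The discarded terms contribute $O(Y^{O_K(\tau)-\rho(\sigma_0)})$, which is negligible for small $\tau$. Thus
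$$\mathbb E_n\mathbb E_{\mathbf x,\mathbf x'}\ \mathrm e\Big(\sum_i\xi_iz_{i,[K]}\Big)\prod_{i,p}\Phi_{i,p}(z_{i,S_p})\tag{2.10}$$
is large.

Next we show that *the Fourier coefficients of $\Phi_{i,p}$ have absolute sum at most $1$*. The variable $z_{S_p}$ occurs only in the factors with $\omega\supseteq S_p$, and there it can be absorbed into $z_\emptyset$. Writing $\mathbf z'$ for the remaining variables, we have
$$\Phi_{i,p}(z)=\mathbb E_{z_\emptyset,\mathbf z'}\,B_1(z_\emptyset,\mathbf z')\,B_2(z_\emptyset+z,\mathbf z')$$
with $1$-bounded $B_1,B_2$. Parseval's identity and Cauchy–Schwarz give the assertion.

**Step 5: Averaging the last variable.** In (2.10), translate the argument of $\Phi_{i_0,p_0}$ by any $u\in[0,Q^{j_0}]$. A Fourier term is multiplied by $\mathrm e(\xi u)$, where $\xi$ is its frequency in $z_{i_0,S_{p_0}}$. If $|\xi|Q^{j_0}\le Y^{-\tau/4}$, this factor is $1+O(Y^{-\tau/4})$. Otherwise the term satisfies $(*)$ with $\sigma=\tau/4$, because of the depth of $(i_0,j_0)$. The coefficients have absolute sum at most $1$, so the total change is negligible, uniformly in $u$.

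Take $u=xQ^{j_0-1}$ and average over $0\le x<X$. The mean defining $\Phi_{i_0,p_0}$ is translation invariant in the other variables. Hence there is a large $\delta$ such that for every $X\le Q$ some $\mathbf z$ satisfies
$$\Big|\mathbb E_{0\le x_S<X\ (S\in\mathcal D_{p_0})}\ \Theta_{i_0,p_0}(\mathbf z+Q^{j_0-1}\mathbf x)\Big|\ge\delta.$$
The factors $F_{i_0,j}$ with $j<j_0$ do not depend on $\mathbf x$, by periodicity. Those with $j>j_0$ vary by at most $Y^{o(1)}X/Q$, which is $o(\delta)$ for a suitable $X=QY^{-o(1)}$. Lemma 2.6(2) now shows that $\|F_{i_0,j_0}\|_{\mathcal D_{p_0}}$ is large. ∎

### 2.7. Sums over primes

**Proposition 2.9.** *Fix a non-integer $c>1$ and $0<\theta<1$. Let $Q=N^{\kappa+o(1)}$, with $\kappa$ fixed and sufficiently small. Let $G(v)=\prod_{j\le\lceil(c+1)/\kappa\rceil}F_j(v/Q^j)$, with digit functions $F_j$. For $w\in\{1,\mu,\Lambda\}$, an interval $I_0\subseteq(N,2N]$ and $0\le u\le N^{c-\theta}$, the quantity*
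$$\mathcal P(G)=\frac1N\sum_{n\in I_0}w(n)\big(G(n^c)-G(n^c+u)\big)$$
*is negligible.*

*Proof.* Suppose that $N^{-1}\sum_{n\in I_0}w(n)g(n^c)$ is large for a $1$-bounded $g$. By Vaughan's identities with parameters $N^{1/4}$ and Cauchy–Schwarz, one of
$$\frac1N\sum_{L\le l_1<2L}\Big|\sum_{l_1n\in I_0}g((l_1n)^c)\Big|,\qquad\frac1{NL}\sum_{L\le l_1,l_2<2L}\Big|\sum_{l_1n,\,l_2n\in I_0}g((l_1n)^c)\overline{g((l_2n)^c)}\Big|$$
is large. Here $1\le L\le2N^{1/2}$, and $L\gg N^{1/4}$ in the second case.

These are sums $\mathcal S$ for systems with $Y=N/L$, $f_i(x)=(l_ix)^c$, $T_i=N^c$, $C_0=2c+1$ and uniformly random $l_i$. In the second case the probability in (2.1) is $O(Y^{-\sigma}+L^{-1})$, as required. We draw two conclusions.

First, Lemma 2.1 gives the known bound
$$\sum_{n\in I_0}w(n)\,\mathrm e(\xi n^c)\ll N^{1-\rho}\qquad(N^{\theta/2-c}\le|\xi|\le N),\tag{2.11}$$
uniformly in $I_0$, with $\rho=\rho(c,\theta)>0$. Put $\theta'=\min(\theta,\rho)/4$.

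Second, apply Proposition 2.8 to $G$ or to its translate by $u$. It shows that $\mathcal P$, as a functional of $F_j$, is controlled by $U^2$ whenever $Q^j\le N^{c-\theta'}$. For small $\kappa$, the measure hypothesis of Lemma 2.7 again follows from Lemma 2.1 and the Erdős–Turán inequality, since $|w(n)|\le N^{o(1)}$.

If $\mathcal P(G)$ were large, we could therefore replace all these $F_j$ by characters and keep it large. We would then have $G(v)=\mathrm e(\xi v)G_1(v)$, where $|\xi|\le N^{o(1)}$ and $G_1$ has Lipschitz constant $O(N^{2\theta'-c})$.

If $|\xi|<N^{\theta/2-c}$, translation by $u$ changes $G$ negligibly. Otherwise (2.11) and partial summation give $\mathcal P(G)\ll N^{2\theta'-\rho}$. Both cases contradict the largeness of $\mathcal P(G)$. ∎

### 2.8. Proof of Theorem 1.3

Suppose that (1.2) fails for every $\delta>0$. Then along some sequence the base and the number of states are $N^{o(1)}$, and the normalized difference in (1.2) is large. After a dyadic decomposition, renaming $N$ and halving $\theta$, we may assume that the sum runs over an interval $I_0\subseteq(N,2N]$. Adding one state, we may assume that the automaton ignores leading zeros.

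Let $Q=N^{\kappa+o(1)}$ be a power of $k$, and let $J=\lceil(c+1)/\kappa\rceil$. Sum over the states reached after each base $Q$ digit. For $0\le v<Q^J$, this writes $a(\lfloor v\rfloor)$ as a sum of $N^{o(1)}$ products
$$\prod_{j\le J}\chi_j(v/Q^j),\tag{2.12}$$
where $\chi_j(y)$ is a $1$-bounded function of $\lfloor Q\{y\}\rfloor$. One product makes a large contribution.

Replace $\chi_j(y)$ by its mean over $[y,y+\varepsilon/Q]$. For $\varepsilon=N^{-o(1)}$ this is a digit function. Its value at $v/Q^j$ changes only if $\{v/Q^{j-1}\}>1-\varepsilon$. For $v=n^c$ or $v=n^c+u$, this happens for $O(\varepsilon N+N^{1-\rho})$ values of $n$. To see this, put $\lambda=N^c/Q^{j-1}$.

- If $\lambda$ is below a small constant, there are no such $n$.
- If $1\ll\lambda\le N^{1/2}$, they lie in $O(\lambda)$ intervals of length $O(\varepsilon N/\lambda)$.
- If $\lambda>N^{1/2}$, use Lemma 2.1 and the Erdős–Turán inequality.

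For a suitable $\varepsilon=N^{-o(1)}$ the smoothed contribution is still large. This contradicts Proposition 2.9 and proves (1.2).

Now put $U=N^{c-1/10}$ and
$$\widetilde a(x)=\frac1U\int_0^Ua(\lfloor x^c+u\rfloor)\,du.\tag{2.13}$$
By (1.2), we may replace $a(\lfloor n^c\rfloor)$ by $\widetilde a(n)$ in all three sums. The function $\widetilde a$ has Lipschitz constant $O(N^{-9/10})$ on $[0,N]$. Substituting $v=x^c$ and using the monotonicity of $v^{1/c-1}$ gives
$$\int_0^N\widetilde a(x)\,dx=\mathcal I(N)+O(U^{1/c}).$$
This proves the formula for $w=1$. For $w=\mu$ and $w=\Lambda-1$, split $[0,N]$ into intervals of length $N^{4/5}$ and apply the short interval estimate of Section 1.2. ∎

## 3. Proof of Theorem 1.1

We may assume that $|a|\le1$, that every state is accessible, and that leading zeros are ignored. By (1.2) with $\theta=1/20$, we can replace $a(\lfloor n^c\rfloor)$ by $\widetilde a(n)$ in sums over $(N/2,N]$, with a power-saving error.

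Let $\mathsf s(m)$ be the state reached on reading $m$, and write $a=g\circ\mathsf s$. Let $\mathbf M$ be the transition matrix for a uniformly random digit. The mean of $a$ over $[Pk^j,(P+1)k^j)$ is $(\mathbf M^jg)(\mathsf s(P))$. After replacing $k$ by a power, we have $\mathbf M^j=\Pi+O(k^{-\eta j})$ for some matrix $\Pi$ and some $\eta>0$. Put
$$h=\Pi g,\qquad a_j(m)=h\big(\mathsf s(\lfloor m/k^j\rfloor)\big).$$
Let $k^{\lambda-1}\le2N^c<k^\lambda$ and $j=\lfloor\lambda/2\rfloor$. In the notation of (2.13),
$$\widetilde a=\widetilde{a_j}+O(k^{-\eta j}+k^j/U),$$
and this error saves a power of $N$. If $a$ has mean value $C$, then $h\equiv C$, and (1.1) follows by dyadic summation.

In general $\mathbf Mh=h$. So for $r\le\lambda/2$, the function $a_{\lambda-r}$ is obtained by averaging $a_j$ over the intervals $[Pk^{\lambda-r},(P+1)k^{\lambda-r})$. By orthogonality,
$$k^{-\lambda}\sum_{m<k^\lambda}|a_j(m)-a_{\lambda-r}(m)|^2=\big((\mathbf M^{\lambda-j}-\mathbf M^r)|h|^2\big)(\mathsf s(0))\ll k^{-\eta r}.$$
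A given real number lies in $[n^c,n^c+U]$ for $O(UN^{1-c})$ values $n\in(N/2,N]$. Therefore
$$\sum_{N/2<n\le N}\big|\widetilde{a_j}(n)-\widetilde{a_{\lambda-r}}(n)\big|\ll Nk^{-\eta r/2}.$$

The function $\widetilde{a_{\lambda-r}}$ has total variation $O(k^r)$ on $[0,N]$. Put $\ell=(\log N)^{3/5}(\log\log N)^{-1/5}$. For $w\in\{\mu,\Lambda-1\}$, partial summation and the Vinogradov–Korobov bounds give, for some $c_2>0$,
$$\sum_{N/2<n\le N}w(n)a(\lfloor n^c\rfloor)\ll N^{1-\delta}+Nk^{-\eta r/2}\log N+k^rN\exp(-c_2\ell).$$
Choose $k^r\asymp\exp(c_2\ell/2)$, sum dyadically, and use the formula for $w=1$ in Theorem 1.3. ∎

For Corollary 1.2, apply Theorems 1.1 and 1.3 to the indicator of a letter. Its logarithmic mean exists by [4]. Partial summation transfers ordinary and logarithmic means in both directions between $a(m)$ and $a(\lfloor x^c\rfloor)$. Prime powers contribute $o(N)$, and $p_n\sim n\log n$, so the assertions about primes follow as well.

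## 4. Proof of Theorem 1.4

### 4.1. Correlations

Following [3], a bounded sequence $b$ is *highly Gowers uniform* if for every $K$ there is $\rho>0$ with $\|b\|_{U^K[N]}\ll N^{-\rho}$. This norm is, up to constants, the $U^K$ norm of $b1_{[0,N)}$ in a cyclic group whose order is comparable to $N$ and exceeds $2KN$.

**Proposition 4.1.** *Let $b_0,\dots,b_{H-1}$ be fixed complex-valued $k$-automatic sequences, and suppose that some $b_{h_0}$ is highly Gowers uniform. Then $N^{-1}\sum_{n\le N}\prod_{h<H}b_h(\lfloor(n+h)^c\rfloor)$ is negligible.*

*Proof.* Normalize so that $|b_h|\le1$, and suppose that the normalized sum over an interval in $(N,2N]$ is large. Take the non-random system with $Y=N$ and $f_i(x)=\binom cix^{c-i}$ for $0\le i\le\lfloor c\rfloor$. Its exponents are distinct, so (2.1) holds. Also
$$(n+h)^c=\sum_if_i(n)h^i+O(N^{\{c\}-1}).$$

Decompose each $b_h$ as in (2.12), without summing over the final state. There are $O(1)$ products, and the factor for the last digit has the form
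$$\chi_{h,1}(y)=b_h\big(P_hQ+\lfloor Q\{y\}\rfloor\big),\qquad P_h=O(1).$$
Smooth the factors as in Section 2.8, obtaining digit functions $F_{h,j}$. The Taylor remainder then has a negligible effect.

Apply Proposition 2.4 to $F_j(\mathbf v)=\prod_hF_{h,j}(\sum_iv_ih^i)$, with $j_0=1$, $\theta=\min(1,(c-1)/2)$, and the vectors
$$(1,0,\dots,0)\qquad\text{and}\qquad(-h,1,0,\dots,0)\quad(h\ne h_0).$$
Each factor $F_{h,1}$ with $h\ne h_0$ is independent of one variable, so it can be absorbed into the cylinder function. The function $F_{h_0,1}$ is an average of translates of $\chi_{h_0,1}$. The latter is the periodization of the restriction $b^*$ of $b_{h_0}$ to $[P_{h_0}Q,(P_{h_0}+1)Q)$, and only $O(1)$ periods are met. It follows that
$$\mathbb E_{\mathbf x}\,g(\mathbf x)\,b^*\Big(v+\sum_\nu\lambda_\nu x_\nu\Big)$$
is large for a cylinder function $g$, an integer $v=O(Q)$ and fixed nonzero integers $\lambda_\nu$.

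Work modulo a sufficiently large prime $q\asymp Q$, and absorb the conditions $0\le x_\nu<X$ into $g$. By (1.3), $\|b^*\|_{U^{K_0}(\mathbb Z/q\mathbb Z)}$ is large. But $b^*$ is a difference of two initial segments of $b_{h_0}$, so this norm is negligible. ∎

### 4.2. Decomposition

Apply [3, Theorem C] to the indicator of each letter $\alpha$. After replacing $k$ by a power, we obtain
$$1_{a(m)=\alpha}=p_\alpha(m)+b_\alpha(m),\qquad p_\alpha(m)=F_\alpha\big(m\bmod q,\ a_{\rm fs}(m),\ a_{\rm bs}(m)\big).$$
Here $\gcd(q,k)=1$, all the sequences are $k$-automatic, and $b_\alpha$ is highly Gowers uniform. The sequences $a_{\rm fs}$ and $a_{\rm bs}$ are forward and backward synchronizing: there is a word $\mathbf w$ such that, if $m$ has expansion $\mathbf{uwv}$, then $a_{\rm fs}(m)$ depends only on $\mathbf v$ and $a_{\rm bs}(m)$ only on $\mathbf u$.

We may lengthen $\mathbf w$, and we assume that it starts with a nonzero digit. Call $m$ *regular* if its expansion contains $\mathbf w$. By considering the last $\lfloor\log_kX\rfloor$ digits, we see that for some $\eta>0$,
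$$\text{an interval of length }X\ge1\text{ contains }O(X^{1-\eta})\text{ irregular integers}.\tag{4.1}$$

The following description of $r(a)$ is essentially that of [11]. For regular $m$, let $\mathcal K(m)$ be the cell of integers congruent to $m$ modulo $q$ whose expansions begin and end with that of $m$. Every $p_\alpha$ is constant on this cell. The sum of $b_\alpha$ over a progression in $[0,N]$ with fixed difference is $o(N)$. So $p_\alpha(m)$ is a limiting frequency of $\alpha$ in each subcell of $\mathcal K(m)$. In particular $p_\alpha(m)\ge0$. Put $\Sigma(m)=\{\alpha:p_\alpha(m)>0\}$.

The automatic set $Z=\{m:p_{a(m)}(m)=0\}$ has density zero. Indeed, split $[0,k^{j+\lambda})$ into progressions according to the first $\lambda$ digits and the residue modulo $qk^\lambda$. On all but a proportion $O(k^{-\eta\lambda})$ of them, every $p_\alpha$ is constant, and such a progression contains $o(k^j)$ elements of $Z$. Let $j\to\infty$ and then $\lambda\to\infty$.

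The expansions of the elements of an automatic set of density zero omit some word [3, Lemma 3.1]. After lengthening $\mathbf w$, we therefore have $a(m)\in\Sigma(m)$ for all regular $m$. Thus $a$ takes exactly the values $\Sigma(m)$ on every subcell of $\mathcal K(m)$. Every cell contains a regular $m$ and meets $\mathcal K(m)$ in a cell. Hence
$$r(a)=\max_{m\text{ regular}}|\Sigma(m)|.\tag{4.2}$$

### 4.3. Lower bound for the complexity

Let $m$ attain the maximum in (4.2), and let $\alpha_0,\dots,\alpha_{H-1}\in\Sigma(m)$. By Proposition 4.1, the number of occurrences of this word at positions $n\le N$ is
$$\sum_{n\le N}\prod_{h<H}p_{\alpha_h}(\lfloor(n+h)^c\rfloor)+o(N).$$
By Lemma 2.1 and Weyl's criterion, $(f_i(n))_{0\le i\le\lfloor c\rfloor}$ is equidistributed modulo every fixed positive integer. In particular, the terms with an irregular argument contribute $o(N)$. The other terms are non-negative. So it suffices to find a set of $n$ of positive upper density for which every $\lfloor(n+h)^c\rfloor$ lies in $\mathcal K(m)$.

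Let $m$ have $\lambda$ digits. Modulo $qk^\lambda$, require that $f_0(n)\in[m+\frac14,m+\frac12]$ and that the other $f_i(n)$ be sufficiently close to $0$. This gives the correct suffix and residue, and it holds on a set of positive density. The prefix is correct when
$$mk^j\le n^c<(n+H)^c<(m+1)k^j.$$
For each large $j$, this defines an interval of length comparable to its endpoints. Thus all $r(a)^H$ words occur.

### 4.4. Upper bound for the complexity

The positions $n<H$ give at most $H$ words. For $n\ge H$, choose $j$ with $k^j\asymp n^{c-1}H^{1/2}$, and put
$$m_h=\lfloor(n+h)^c\rfloor,\qquad P_h=\lfloor m_h/k^j\rfloor\qquad(0\le h<H).$$
The $P_h$ are non-decreasing and lie in an interval of length $O(H^{1/2})$. Each value is taken on a run of $O(H^{1/2})$ consecutive $h$. By (4.1), $P_h$ is irregular for only $O(H^{1-\eta/2})$ values of $h$. On a run where $P_h$ is regular, $m_h$ is regular and $a_{\rm bs}(m_h)$ is constant.

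There are $\exp(o(H))$ ways to specify the runs, which of them are regular, the value of $a_{\rm bs}$ on each regular run, and the letters $a(m_h)$ on the other runs. By [6, Theorems 1.2 and 1.3], synchronizing and periodic sequences are deterministic along $\lfloor n^c\rfloor$. So there are also only $\exp(o(H))$ possibilities for the word $(m_h\bmod q,\ a_{\rm fs}(m_h))_{h<H}$.

These data determine $\Sigma(m_h)$ on the regular runs. By (4.2), at most $r(a)$ choices remain for each letter. This completes the proof of Theorem 1.4. ∎
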